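\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{cite}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[A Nash--Kuiper theorem in codimension $n$]{A short proof of a Nash--Kuiper theorem for isometric immersions in codimension $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study isometric immersions of an $n$-dimensional domain with a $C^{1}$ metric into $\R^{2n}$. For $n\geq3$, Zhao proved that short immersions are uniform limits of $C^{1,\theta}$ isometric immersions, with explicit $C^{1}$ bounds, if $\theta<1/n$ for odd $n$ and $\theta<1/(n+1)$ for even $n$. We give a short proof in which each stage of the iteration is one explicit perturbation. It does not distinguish odd and even dimensions, and it yields every $\theta<1/2$.
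\end{abstract}

\maketitle

\section{Introduction and main results}

An immersion $u$ of a Riemannian manifold into Euclidean space is isometric when it induces the given metric $g$. On a domain $\Omega\subset\R^{n}$ this is the system
\begin{align*}
u^{\sharp}e:=\nabla u^{t}\nabla u=g
\end{align*}
of $n_{\ast}=n(n+1)/2$ equations. An immersion is called short if $u^{\sharp}e<g$ on $\overline{\Omega}$ as quadratic forms. Nash \cite{N} and Kuiper \cite{Ku} showed that in any positive codimension a short immersion is a uniform limit of $C^{1}$ isometric immersions. It is natural to ask for which $\theta$ these can be taken in $C^{1,\theta}$.

In codimension one, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} confirmed the range $\theta<1/(1+2n_{\ast})$ announced by Borisov. After improvements in \cite{DIS,CHI}, Inauen \cite{I} reached $\theta<1/(2n-1)$. In codimension $k$, Lewicka and Li \cite{LL} obtained $\theta<1/(1+2n_{\ast}/k)$ for $C^{2}$ metrics. For such metrics every $\theta<1$ is attained when $k=n_{\ast}-n+1$, by \cite{L2} for $n=2$ and by \cite{CHIL,IL} in general. For $C^{1}$ metrics, K\"all\'en \cite{Ka} and Cao and Inauen \cite{CI} constructed isometric embeddings for every $\theta<1/2$. The codimension in these last results grows at least quadratically with $n$.

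We are concerned with the target $\R^{2n}$. For $n\geq3$, Cao and Sz\'ekelyhidi \cite{CS} proved the approximation theorem with $\theta<1/(n+2)$. On domains, Zhao \cite{Z} raised this to $\theta<1/n$ for odd $n$ and $\theta<1/(n+1)$ for even $n$, and added $C^{1}$ estimates. A stage of that proof consists of $[3n/2]$ successive perturbations, and it contains two inner iterations: a decomposition of K\"all\'en type and a repeated integration by parts. Our purpose is to prove Zhao's theorem with one perturbation per stage and no inner iteration. The argument gives the following stronger statement, where $\|f\|_{0}=\sup_{\overline{\Omega}}|f|$ and $\|f\|_{1}=\|f\|_{0}+\sum_{j}\|\partial_{j}f\|_{0}$.

\begin{theorem}\label{main}
Let $n\geq2$, let $\Omega\subset\R^{n}$ be a smooth bounded domain, and let $g$ be a $C^{1}$ Riemannian metric on $\overline{\Omega}$. Let $\bar{u}\in C^{1}(\overline{\Omega},\R^{2n})$ be a short immersion, and put $\mathcal{D}=\|\tr(g-\bar{u}^{\sharp}e)\|_{0}^{1/2}$. For every $0<\theta<1/2$ and $\varepsilon>0$ there is an isometric immersion $u\in C^{1,\theta}(\overline{\Omega},\R^{2n})$ with
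\begin{align*}
\|u-\bar{u}\|_{0}<\varepsilon,\quad\|u\|_{1}\leq\|\bar{u}\|_{1}+n\mathcal{D}+\varepsilon,\quad\|\nabla(u-\bar{u})\|_{0}\leq(n+1)\mathcal{D}+\varepsilon.
\end{align*}
\end{theorem}

\begin{remark}
This contains Theorem 1.1 of \cite{Z}, including its $C^{1}$ estimates. These have constants $\mathcal{G}_{\ast}=2\bar{c}_{4}N_{\ast}B$ and $\mathcal{K}_{\ast}=16\sqrt{2}N_{\ast}B$ in place of $n\mathcal{D}$ and $(n+1)\mathcal{D}$. Here $B$ bounds the amplitudes in decompositions $\sum_{i=1}^{N_{\ast}}\bar{a}_{i}^{2}\xi_{i}\otimes\xi_{i}$, with $|\xi_{i}|=1$ and $N_{\ast}\geq n_{\ast}$, of fields converging uniformly to $g-\bar{u}^{\sharp}e$. The constant $\bar{c}_{4}\geq1$ compares the first derivatives of a spiral with its amplitude. Taking traces gives $\mathcal{D}^{2}\leq N_{\ast}B^{2}$. Hence $N_{\ast}B\geq n\mathcal{D}/\sqrt{2}$, so that $\mathcal{G}_{\ast}\geq n\mathcal{D}$ and $\mathcal{K}_{\ast}\geq(n+1)\mathcal{D}$. The assumptions in \cite{Z} that $\Omega$ is simply connected and that $\bar{u}\in C^{1,\varepsilon}$ are not needed. For $n=2$, stronger results are known \cite{L2}.
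\end{remark}

\begin{remark}
The idea is to split the metric error along the $n^{2}$ directions $e_{i}+\tau e_{j}$, with $\tau$ small. For fixed $i$ these directions are almost parallel. We put the $n$ corresponding corrugations on a single normal vector, as different harmonics of one frequency. Their interactions then form a symmetric gradient up to $O(\tau^{2})$, which an explicit tangential displacement removes. The $i$-th normal serves the $i$-th axis at every stage. Consequently the error caused by the second fundamental form has the same shape as these interactions, and the same formula removes it. Finally, all iterates are holomorphic near $\overline{\Omega}$, so Cauchy's estimate takes the place of mollifying them.
\end{remark}

\begin{remark}
Several ingredients are borrowed. The iteration and the spirals of Lemma \ref{initial} are Nash's \cite{N}, corrugations are Kuiper's \cite{Ku}, and the simultaneous use of many normals goes back to K\"all\'en \cite{Ka}. Geometric sequences of parameters are used as in \cite{CDS}. Cancelling oscillatory errors by a tangential displacement is the integration by parts of Cao, Hirsch and Inauen \cite{CHI}. The reduction of a stage to a von K\'arm\'an type identity such as \eqref{vk} is made systematic by Inauen and Lewicka \cite{IL}. The closest construction is Inauen's \cite{I}, which groups the directions into $n$ families and exploits the shape of the Hessian within a family. Separate bounds for the normal components of the Hessian appear in \cite{LL}. Analytic approximation on shrinking complex neighbourhoods is standard in KAM theory \cite{M}. To our knowledge, the use of almost parallel directions on one normal, together with the weighted bound \eqref{hyp2}, is new, and so is the exponent $1/2$ in $\R^{2n}$ for $n\geq3$.
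\end{remark}

Section \ref{sec2} fixes the notation and proves three elementary lemmas. Section \ref{sec3} constructs one stage, in Proposition \ref{stage}, and deduces Theorem \ref{main}. Section \ref{sec4} comments on the exponent.

\section{Preliminaries}\label{sec2}

\subsection{Notation and auxiliary estimates}
Let $e_{1},\dots,e_{n}$ be the standard basis and $I$ the identity matrix. We write $\sym A=\frac{1}{2}(A+A^{t})$ and $a\odot b=\sym(a\otimes b)$. The norm $|\cdot|$ of a vector, matrix or tensor is the square root of the sum of the squared moduli of its entries.

For a compact set $K\subset\R^{n}$ and $r>0$, put
\begin{align*}
K_{r}=\{z\in\C^{n}:\operatorname{dist}(z,K)<r\}.
\end{align*}
We call a map on $K_{r}$ \emph{analytic} if it is holomorphic and takes real values at real points. Transposes and dot products involve no complex conjugation, so $u^{\sharp}e$ is analytic whenever $u$ is. For analytic $f$, Cauchy's estimate reads
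\begin{align}\label{cauchy}
\sup_{K_{r/2}}|\nabla^{k}f|\leq Cr^{-k}\sup_{K_{r}}|f|,
\end{align}
where $C$ depends only on $k$ and the dimensions.

\begin{lemma}\label{gauss}
Let $g$ be a Lipschitz field of real symmetric matrices on $\R^{n}$. There is $L>0$ such that for every $r>0$ some analytic symmetric field $g^{(r)}$ on $\C^{n}$ satisfies
\begin{align*}
|g^{(r)}(z)-g(\re z)|\leq Lr\quad\text{whenever }|\im z|\leq r.
\end{align*}
\end{lemma}

\begin{proof}
Put $g^{(r)}(z)=(\sqrt{\pi}r)^{-n}\int_{\R^{n}}\exp(-(z-y)\cdot(z-y)/r^{2})g(y)\,dy$. By analytic continuation, the kernel has integral $1$ for every $z\in\C^{n}$. If $x=\re z$ and $|\im z|\leq r$, its modulus is at most $(\sqrt{\pi}r)^{-n}\exp(1-|x-y|^{2}/r^{2})$. Integrate this against $|g(y)-g(x)|\leq\operatorname{Lip}(g)|x-y|$.
\end{proof}

\subsection{Decomposition of symmetric matrices}
For $0<\tau\leq1/8$ and $1\leq i,j\leq n$, define
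\begin{align*}
M_{ij}=e_{i}\otimes e_{i}+2\tau\,e_{i}\odot e_{j},\qquad H=\sum_{i,j=1}^{n}M_{ij}.
\end{align*}
Thus $M_{ij}$ equals $(e_{i}+\tau e_{j})\otimes(e_{i}+\tau e_{j})$ up to a term of size $\tau^{2}$.

\begin{lemma}\label{decomp}
Let $B$ be an analytic symmetric matrix field on $K_{r}$ with $|B|\leq\tau/n$. Then $H+B=\sum_{i,j}a_{ij}^{2}M_{ij}$ for some analytic functions $a_{ij}$ on $K_{r}$ with $|a_{ij}|\leq2$.
\end{lemma}

\begin{proof}
Set $c_{ij}=B_{ij}/(2\tau)$ for $j\neq i$, and $c_{ii}=(B_{ii}-\sum_{j\neq i}c_{ij})/(1+2\tau)$. The matrix $\sum c_{ij}M_{ij}$ has off-diagonal entries $\tau(c_{ij}+c_{ji})$ and diagonal entries $\sum_{j}c_{ij}+2\tau c_{ii}$, so it equals $B$. Moreover $|c_{ij}|\leq1/(2n)$ for $j\neq i$, and $|c_{ii}|\leq1/2$. Take the principal roots $a_{ij}=\sqrt{1+c_{ij}}$.
\end{proof}

To measure how closely a symmetric matrix $A$ is aligned with the $i$-th axis, we use the norm
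\begin{align*}
|A|_{i}=\max\Big\{|A_{ii}|,\ \tau^{-1}\max_{j\neq i}|A_{ij}|,\ \tau^{-2}\max_{j,k\neq i}|A_{jk}|\Big\}.
\end{align*}
Note that $|A|_{i}\leq\tau^{-2}|A|$.

The last lemma of this section provides normal vectors.

\begin{lemma}\label{frame}
Every smooth immersion of $\overline{\Omega}$ into $\R^{2n}$ has $n$ smooth orthonormal normal vector fields.
\end{lemma}

\begin{proof}
The normal bundle has rank $n$, and its sum with the trivial tangent bundle is trivial. As a compact connected $n$-manifold with nonempty boundary, $\overline{\Omega}$ is homotopy equivalent to a complex of dimension at most $n-1$. A stably trivial bundle whose rank exceeds the dimension of the base complex is trivial \cite[Lemma 3.5]{KM}. Smooth a trivializing frame within the bundle and orthonormalize it.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec3}

One approximate normal frame $\nu=(\nu_{1},\dots,\nu_{n})$, viewed as a $2n\times n$ matrix field, will serve for the whole iteration. For a map $f$ with $2n$ components, let $\nu_{i}\cdot\nabla^{2}f$ be the matrix with entries $\nu_{i}\cdot\partial_{j}\partial_{k}f$, and put
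\begin{align*}
|\nabla^{2}f|_{\nu}=|\nabla^{2}f|+\max_{i}|\nu_{i}\cdot\nabla^{2}f|_{i}.
\end{align*}
The following proposition is one stage. It adds $\delta H+E$ to the induced metric, with an error that is smaller than the admissible size of $E$ by a factor of order $\tau$.

\begin{prop}\label{stage}
For every $\Lambda\geq1$ there is $C_{\ast}=C_{\ast}(n,\Lambda)\geq1$ with the following property. Let $K\subset\R^{n}$ be compact, $0<\tau\leq1/8$, $0<\delta\leq\tau^{4}$ and $\lambda>0$. Let a $\C^{2n}$-valued map $u$, a $2n\times n$ matrix field $\nu$ and a symmetric $n\times n$ matrix field $E$ be analytic on $K_{1/(\tau\lambda)}$, and suppose that on this set
\begin{gather}
|\nabla u|+|(u^{\sharp}e)^{-1}|+|\nu|\leq\Lambda,\qquad|\nabla u^{t}\nu|+|\nu^{t}\nu-I|\leq\tau^{2},\label{hyp1}\\
|\nabla\nu|+|\nabla^{2}u|_{\nu}\leq\delta^{1/2}\lambda,\label{hyp2}\\
|E|\leq\tau\delta/n.\label{hyp3}
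\end{gather}
Then there is an analytic map $p:K_{1/\lambda}\to\C^{2n}$ such that
\begin{gather}
\lambda|p|+|\nabla p|+\lambda^{-1}|\nabla^{2}p|_{\nu}\leq C_{\ast}\delta^{1/2},\label{con1}\\
|(u+p)^{\sharp}e-u^{\sharp}e-\delta H-E|\leq C_{\ast}\tau^{2}\delta.\label{con2}
\end{gather}
\end{prop}

\subsection{Construction of the perturbation}
In this subsection $C$ and the constants in $O(\cdot)$ depend only on $n$ and $\Lambda$. In particular they are independent of $K$, $\tau$, $\delta$ and $\lambda$. We first treat one normal direction at frequency one. The matrix $A$ below stands for the second fundamental form in that direction.

\begin{lemma}\label{axis}
Fix $i\in\{1,\dots,n\}$ and $0<\tau\leq1/8$. Let the functions $a_{1},\dots,a_{n}$ and the symmetric matrix field $A$ be analytic on $K_{1/\tau}$, with $|a_{j}|\leq2$ and $|A|_{i}\leq1$. Then there are analytic $v:K_{2}\to\C$ and $w:K_{2}\to\C^{n}$ such that $|v|+|w|+|\nabla^{2}v|_{i}\leq C$ and
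\begin{align}\label{vk}
\nabla v\otimes\nabla v-2vA+2\sym\nabla w=\sum_{j=1}^{n}a_{j}^{2}M_{ij}+O(\tau^{2}).
\end{align}
\end{lemma}

\begin{proof}
We work with trigonometric polynomials $f(z,t)$ in $t$, of degree at most $2n$, whose coefficients are analytic in $z$. For these, $\nabla$ acts on $z$ only, $f_{t}=\partial_{t}f$, and $\langle f\rangle$ is the mean over $t\in[0,2\pi]$. Bounds on $f$ refer to its coefficients.

Write $A=A_{ii}\,e_{i}\otimes e_{i}+2e_{i}\odot b+O(\tau^{2})$, where $b=\sum_{j\neq i}A_{ij}e_{j}=O(\tau)$. Define
\begin{gather*}
V(z,t)=\sqrt{2}\sum_{j=1}^{n}\frac{a_{j}(z)}{j}\sin\big(j(t+\tau z_{j})\big),\\
\alpha=V_{t}^{2}-2A_{ii}V,\qquad\beta=V_{t}\nabla V-2Vb.
\end{gather*}
We have
\begin{align*}
V_{t}&=\sqrt{2}\sum_{j}a_{j}\cos\big(j(t+\tau z_{j})\big),\\
\nabla V&=\sqrt{2}\sum_{j}\Big(\tau a_{j}\cos\big(j(t+\tau z_{j})\big)e_{j}+\frac{1}{j}\sin\big(j(t+\tau z_{j})\big)\nabla a_{j}\Big).
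\end{align*}
Since $\langle V\rangle=0$ and different harmonics are orthogonal,
\begin{align}\label{means}
\langle\alpha\rangle=\sum_{j}a_{j}^{2},\qquad\langle\beta\rangle=\tau\sum_{j}a_{j}^{2}e_{j}.
\end{align}
Let $\phi$ and $\psi$ be the solutions with zero mean of
\begin{align}\label{correctors}
2\phi_{t}=\langle\alpha\rangle-\alpha,\qquad\psi_{t}=\langle\beta\rangle-\beta-\nabla\phi.
\end{align}
They exist because both right-hand sides have zero mean.

On $K_{1/\tau}$ we have $|\im(\tau z_{j})|<1$. Two applications of \eqref{cauchy} therefore give, in turn,
\begin{align*}
V,\ \alpha,\ \phi&=O(1)&&\text{on }K_{1/\tau},\\
\nabla V,\ \nabla\phi,\ \beta,\ \psi&=O(\tau)&&\text{on }K_{1/(2\tau)},\\
\nabla^{2}V,\ \nabla\psi&=O(\tau^{2})&&\text{on }K_{1/(4\tau)}\supset K_{2}.
\end{align*}
The same bounds hold for the $t$-derivatives. On $K_{2}$ they remain valid pointwise after the substitution $t=z_{i}$, because $|\im z_{i}|<2$.

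Now set
\begin{align*}
v(z)=V(z,z_{i}),\qquad w(z)=\phi(z,z_{i})e_{i}+\psi(z,z_{i}).
\end{align*}
Both are bounded by $C$. With the right-hand sides evaluated at $t=z_{i}$,
\begin{align*}
\nabla v=V_{t}e_{i}+\nabla V,\qquad\nabla^{2}v=V_{tt}\,e_{i}\otimes e_{i}+2e_{i}\odot\nabla V_{t}+\nabla^{2}V.
\end{align*}
In particular $|\nabla^{2}v|_{i}\leq C$. Furthermore,
\begin{align*}
\nabla v\otimes\nabla v-2vA&=\alpha\,e_{i}\otimes e_{i}+2e_{i}\odot\beta+O(\tau^{2}),\\
2\sym\nabla w&=2\phi_{t}\,e_{i}\otimes e_{i}+2e_{i}\odot(\nabla\phi+\psi_{t})+O(\tau^{2}).
\end{align*}
By \eqref{correctors}, the sum of these two lines is $\langle\alpha\rangle e_{i}\otimes e_{i}+2e_{i}\odot\langle\beta\rangle+O(\tau^{2})$. In view of \eqref{means}, this is \eqref{vk}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stage}]
Replacing $K,u,\nu,E$ by $\lambda K$, $\lambda u(\cdot/\lambda)$, $\nu(\cdot/\lambda)$, $E(\cdot/\lambda)$, we may assume that $\lambda=1$. By \eqref{hyp3} and Lemma \ref{decomp},
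\begin{align*}
H+E/\delta=\sum_{i,j}a_{ij}^{2}M_{ij}\quad\text{on }K_{1/\tau}.
\end{align*}
By \eqref{hyp2}, the matrices $A_{i}=\delta^{-1/2}\nu_{i}\cdot\nabla^{2}u$ satisfy $|A_{i}|_{i}\leq1$. For each $i$, apply Lemma \ref{axis} to $a_{i1},\dots,a_{in}$ and $A_{i}$, obtaining $v_{i}$ and $w_{i}$. Put $v=(v_{1},\dots,v_{n})^{t}$ and $w=\sum_{i}w_{i}$, and define on $K_{2}$
\begin{align*}
p=\delta^{1/2}(\nu v+q),\qquad q=\nabla u\,(u^{\sharp}e)^{-1}\big(\delta^{1/2}w-(\nabla u^{t}\nu)v\big).
\end{align*}
The term $q$ is chosen so that
\begin{align}\label{tangent}
\nabla u^{t}p=\delta w.
\end{align}

Since $\delta^{1/2}\leq\tau^{2}$, \eqref{hyp1} and \eqref{hyp2} show that $q$ and $\nabla\nu$ are $O(\tau^{2})$ on $K_{2}$. By \eqref{cauchy}, their derivatives up to order two are $O(\tau^{2})$ on $K_{1}$, and those of $v$ are $O(1)$ there. Hence, on $K_{1}$,
\begin{align}\label{expand}
\nabla^{k}p=\delta^{1/2}\Big(\sum_{i}\nu_{i}\otimes\nabla^{k}v_{i}+O(\tau^{2})\Big),\qquad k=0,1,2.
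\end{align}
As $\nu^{t}\nu=I+O(\tau^{2})$, it follows that $\nu_{i}\cdot\nabla^{2}p=\delta^{1/2}(\nabla^{2}v_{i}+O(\tau^{2}))$, and so $|\nu_{i}\cdot\nabla^{2}p|_{i}\leq C\delta^{1/2}$. Together with \eqref{expand}, this proves \eqref{con1}.

The product rule gives the identity
\begin{align*}
(u+p)^{\sharp}e-u^{\sharp}e=\nabla p^{t}\nabla p-2p\cdot\nabla^{2}u+2\sym\nabla(\nabla u^{t}p).
\end{align*}
Insert \eqref{tangent} and \eqref{expand}, and use $\nu^{t}\nu=I+O(\tau^{2})$ and $|\nabla^{2}u|\leq\delta^{1/2}$. The right-hand side becomes
\begin{align*}
\delta\sum_{i}\big(\nabla v_{i}\otimes\nabla v_{i}-2v_{i}A_{i}+2\sym\nabla w_{i}\big)+O(\tau^{2}\delta).
\end{align*}
By \eqref{vk}, this equals $\delta H+E+O(\tau^{2}\delta)$, which proves \eqref{con2}.
\end{proof}

\subsection{Construction of the initial immersion}
The iteration starts from an almost isometric polynomial map. Nash's construction provides one, and no control of its second derivatives is required.

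\begin{lemma}\label{initial}
Let $\tilde{g}$ be a continuous metric on $\overline{\Omega}$ such that $h:=\tilde{g}-\bar{u}^{\sharp}e>0$. For every $\sigma>0$ there is a real polynomial map $u_{0}$, which is an immersion of $\overline{\Omega}$ into $\R^{2n}$, with
\begin{align*}
\|u_{0}-\bar{u}\|_{0}<\sigma,\quad\|u_{0}^{\sharp}e-\tilde{g}\|_{0}<\sigma,\quad\|\nabla(u_{0}-\bar{u})\|_{0}<(n+1)\|\tr h\|_{0}^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
The open stars of the vertices of a fine triangulation of $\R^{n}$ form a cover by small sets, of multiplicity $n+1$. So there are finitely many smooth functions $\chi_{c}\geq0$ and points $x_{c}\in\overline{\Omega}$ such that $\sum_{c}\chi_{c}^{2}=1$ on $\overline{\Omega}$, at most $n+1$ of the $\chi_{c}$ are nonzero at any point, and
\begin{align*}
\Big\|h-\sum_{c}\chi_{c}^{2}h(x_{c})\Big\|_{0}<\sigma/2.
\end{align*}
By the spectral theorem, $h(x_{c})=\sum_{k=1}^{n}\xi_{ck}\otimes\xi_{ck}$ with $\xi_{ck}\in\R^{n}$. The Cauchy--Schwarz inequality gives
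\begin{align}\label{amplitudes}
\sum_{c,k}\chi_{c}|\xi_{ck}|\leq\sqrt{n(n+1)}\,\|\tr h\|_{0}^{1/2}\quad\text{on }\overline{\Omega}.
\end{align}

Start from a smooth immersion that is sufficiently close to $\bar{u}$ in $C^{1}$. For each pair $(\chi,\xi)=(\chi_{c},\xi_{ck})$ in turn, replace the current immersion $f$ by
\begin{align*}
f+\omega^{-1}\chi\big(\sin(\omega\xi\cdot x)\eta_{1}+\cos(\omega\xi\cdot x)\eta_{2}\big),
\end{align*}
where $\eta_{1},\eta_{2}$ are orthonormal normals to $f$ from Lemma \ref{frame}. As $\omega\to\infty$, the map changes by $O(\omega^{-1})$, and its gradient changes by $\chi\,\eta\otimes\xi+O(\omega^{-1})$ with $\eta$ a unit normal to $f$. Therefore the induced metric changes by $\chi^{2}\xi\otimes\xi+O(\omega^{-1})$, and the new map is an immersion for large $\omega$.

Take each $\omega$ large enough. By \eqref{amplitudes} and $\sqrt{n(n+1)}<n+1$, the final map satisfies the three strict inequalities. So does any polynomial map close enough to it in $C^{1}(\overline{\Omega})$, and such maps exist by the Weierstrass theorem.
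\end{proof}

\subsection{The proof of Theorem \ref{main}}
Let $K=\overline{\Omega}$. Extend $g$ to a Lipschitz symmetric field on $\R^{n}$, and let $L$ be given by Lemma \ref{gauss}. Put
\begin{align*}
\Lambda=2+2\max_{K}\big(\sqrt{\tr g}+|g^{-1}|+\sqrt{n}\big),
\end{align*}
and let $C_{\ast}$ be the constant of Proposition \ref{stage}. We choose $\tau$, $\delta_{0}$, the pair $(u_{0},\nu)$, and $\lambda_{0}$, in this order.

\smallskip
{\bf Step 1. The parameters.} Since $\theta<1/2$, we can fix $\tau\leq1/8$ so small that $\kappa:=2nC_{\ast}\tau$ satisfies
\begin{align}\label{tau}
\kappa\leq1/4,\qquad(1+C_{\ast})\tau\leq\kappa^{1/2},\qquad\kappa^{1/2}<\tau^{\theta}.
\end{align}
For $m\geq0$ define
\begin{align*}
\delta_{m}=\delta_{0}\kappa^{m},\qquad s_{m}=\frac{\delta_{m}}{1-\kappa},\qquad\lambda_{m}=\lambda_{0}\tau^{-m},\qquad r_{m}=\frac{1}{\tau\lambda_{m}}.
\end{align*}
Then $s_{m}-s_{m+1}=\delta_{m}$, $r_{m+1}=1/\lambda_{m}$ and $\sum_{m}\delta_{m}^{1/2}\leq2\delta_{0}^{1/2}$. Write $g_{m}=g^{(r_{m})}$ and, once $u_{m}$ is defined,
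\begin{align*}
E_{m}=g_{m}-s_{m}H-u_{m}^{\sharp}e.
\end{align*}

\smallskip
{\bf Step 2. The initial data.} Take $\delta_{0}\leq\tau^{4}$ so small that $g-s_{0}H>\bar{u}^{\sharp}e$ on $K$ and $2C_{\ast}\delta_{0}^{1/2}\leq\varepsilon/2$. Lemma \ref{initial} with $\tilde{g}=g-s_{0}H$ gives a polynomial immersion $u_{0}$ such that
\begin{align}\label{start}
\|u_{0}-\bar{u}\|_{0}<\frac{\varepsilon}{2},\quad\|g-s_{0}H-u_{0}^{\sharp}e\|_{0}<\frac{\tau\delta_{0}}{2n},\quad\|\nabla(u_{0}-\bar{u})\|_{0}<(n+1)\mathcal{D}.
\end{align}
Let $\nu$ be a real polynomial approximation, uniform on $K$, of an orthonormal normal frame of $u_{0}$ from Lemma \ref{frame}. Note that $\|u_{0}^{\sharp}e-g\|_{0}\leq C(n)\delta_{0}$. So, if $\delta_{0}$ is small in terms of $g$ and the approximation is close enough, then on $K$
\begin{align}\label{margin}
|\nabla u_{0}|+|(u_{0}^{\sharp}e)^{-1}|+|\nu|<\Lambda/2,\qquad|\nabla u_{0}^{t}\nu|+|\nu^{t}\nu-I|<\tau^{2}/2.
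\end{align}
We also take $\delta_{0}$ so small, in terms of $\Lambda$, $\tau$ and $C_{\ast}$ only, that at any real or complex point
\begin{align}\label{robust}
\text{\eqref{margin} and }|\nabla u-\nabla u_{0}|\leq2C_{\ast}\delta_{0}^{1/2}\text{ imply \eqref{hyp1}.}
\end{align}
The bound on $(u^{\sharp}e)^{-1}$ here comes from the Neumann series.

Now $u_{0}$ and $\nu$ are fixed polynomials, and $r_{0}\to0$ as $\lambda_{0}\to\infty$. By continuity, \eqref{start} and Lemma \ref{gauss}, we can choose $\lambda_{0}\geq1$ so large that $2Lr_{0}\leq C_{\ast}\tau^{2}\delta_{0}$, that \eqref{margin} holds on $K_{r_{0}}$, and that the following holds for $m=0$:
\begin{align}\label{induct}
|\nabla\nu|+|\nabla^{2}u_{m}|_{\nu}\leq\delta_{m}^{1/2}\lambda_{m},\qquad|E_{m}|\leq\tau\delta_{m}/n\qquad\text{on }K_{r_{m}}.
\end{align}

\smallskip
{\bf Step 3. The iteration.} Suppose that $u_{m}=u_{0}+\sum_{l<m}p_{l}$ is analytic on $K_{r_{m}}$ and satisfies \eqref{induct}, with $|\nabla p_{l}|\leq C_{\ast}\delta_{l}^{1/2}$ for $l<m$. By \eqref{robust}, it satisfies \eqref{hyp1} as well. Proposition \ref{stage}, applied to $u_{m},\nu,E_{m},\delta_{m},\lambda_{m}$, gives an analytic map $p_{m}$ on $K_{r_{m+1}}$ with $|\nabla p_{m}|\leq C_{\ast}\delta_{m}^{1/2}$. Put $u_{m+1}=u_{m}+p_{m}$. By \eqref{con1} and \eqref{tau},
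\begin{align*}
|\nabla\nu|+|\nabla^{2}u_{m+1}|_{\nu}\leq(1+C_{\ast})\delta_{m}^{1/2}\lambda_{m}\leq\delta_{m+1}^{1/2}\lambda_{m+1}.
\end{align*}
Next,
\begin{align*}
E_{m+1}=(g_{m+1}-g_{m})-\big(u_{m+1}^{\sharp}e-u_{m}^{\sharp}e-\delta_{m}H-E_{m}\big).
\end{align*}
Since $\tau\leq\kappa$, the ratio $r_{m}/\delta_{m}$ does not increase with $m$. Hence Lemma \ref{gauss} gives $|g_{m+1}-g_{m}|\leq2Lr_{m}\leq C_{\ast}\tau^{2}\delta_{m}$ on $K_{r_{m+1}}$. Together with \eqref{con2}, this yields
\begin{align*}
|E_{m+1}|\leq2C_{\ast}\tau^{2}\delta_{m}=\tau\delta_{m+1}/n.
\end{align*}
Thus \eqref{induct} holds for $m+1$, and the induction continues.

\smallskip
{\bf Step 4. The limit.} Let $x,y\in K$. If $|x-y|<1/\lambda_{m}$, the segment from $x$ to $y$ lies in $K_{1/\lambda_{m}}$. So \eqref{con1} gives in all cases
\begin{align*}
|\nabla p_{m}(x)-\nabla p_{m}(y)|\leq2C_{\ast}\delta_{m}^{1/2}\min\{1,\lambda_{m}|x-y|\}\leq2C_{\ast}\delta_{m}^{1/2}\lambda_{m}^{\theta}|x-y|^{\theta}.
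\end{align*}
By \eqref{tau}, $\sum_{m}\delta_{m}^{1/2}\lambda_{m}^{\theta}<\infty$. Therefore $u_{m}$ converges in $C^{1,\theta}(\overline{\Omega},\R^{2n})$ to a map $u$. Since $u_{m}^{\sharp}e=g_{m}-s_{m}H-E_{m}\to g$ on $K$, the map $u$ is an isometric immersion.

By \eqref{con1}, both $\|u-u_{0}\|_{0}$ and $\|\nabla(u-u_{0})\|_{0}$ are at most $2C_{\ast}\delta_{0}^{1/2}\leq\varepsilon/2$. With \eqref{start}, this gives the first and third estimates of the theorem. Finally,
\begin{align*}
|\partial_{j}u|^{2}=g_{jj}\leq|\partial_{j}\bar{u}|^{2}+\mathcal{D}^{2},
\end{align*}
so $\|\partial_{j}u\|_{0}\leq\|\partial_{j}\bar{u}\|_{0}+\mathcal{D}$. Summing over $j$ and adding $\|u\|_{0}\leq\|\bar{u}\|_{0}+\varepsilon$ gives the second estimate. \qed

\section{Further remarks on the exponent}\label{sec4}

The number $1/2$ enters the proof twice. First, Lemma \ref{axis} leaves an error of order $\tau^{2}$, while Lemma \ref{decomp} accepts errors of order $\tau$. The metric error thus falls by a factor of order $\tau$ while the frequency grows by the factor $\tau^{-1}$. Second, the error of order $r_{m}$ made in smoothing a $C^{1}$ metric must stay below $\delta_{m}$, which leads to the same relation. A smoother metric would relax the second constraint but not the first. Our argument does not decide whether $1/2$ can be exceeded for smooth metrics and target $\R^{2n}$ when $n\geq3$.

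\end{document}
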